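\documentclass[reqno,12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\aff}{\mathbb A}
\newcommand{\proj}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\numberwithin{equation}{section}

\title[Complete intersections of quadrics and cubics]{On the irrationality of complete intersections of quadrics and cubics}
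\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a very general complex complete intersection of two quadrics and a cubic is not retract rational in any positive dimension. The same holds for every multidegree of codimension at least two other than $(2,\dots,2)$ and $(2,3)$, and there are examples over $\Q$ in each case. We also show that the generic fibre of a very general pencil of cubic hypersurfaces of any dimension at least two has no decomposition of the diagonal. The proofs rest on the behaviour of $R$-equivalence on one cubic hypersurface over a Laurent field of characteristic $2$.
\end{abstract}

\maketitle

\section{Introduction}

Voisin \cite{Voi15} and Colliot-Th\'el\`ene--Pirutka \cite{CTP16} disprove stable rationality by specializing zero-cycles. Nicaise--Shinder \cite{NS19} and Kontsevich--Tschinkel \cite{KT19} specialize birational types instead, and Nicaise--Ottem \cite{NO22} apply their method to many complete intersections. Pavic--Schreieder \cite{PS23} give a version for cycles, which Lange \cite{Lan24} extends to all strictly semi-stable degenerations, with a view towards further complete intersections. The underlying problem is to decide for which multidegrees and dimensions a very general complete intersection is stably or retract rational.

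This problem was recently solved when one of the equations has degree at least $4$. After the logarithmic bounds of \cite{Sch19,LS24}, Hotchkiss \cite{Hot26} treated hypersurfaces of degree at least $5$ in all dimensions, and B\"ohning--von Bothmer--Pirutka--Zhang \cite{BBPZ26} treated quartics. Liang--Xu \cite{LX26} extend these results to complete intersections and to all characteristics. Much less is known if all equations are quadrics or cubics. There are results for threefolds \cite{HT19,EFS25}, for $(2,3)$ fourfolds and $(3,3)$ fivefolds \cite{NO22,Ska21,LSk23}, and in Fano index at most $2$ \cite[Theorem 1.2]{LZ25}. For a fixed multidegree, each of them covers finitely many dimensions. Our main result has no restriction on the dimension.

A proper $k$-variety $X$ is \emph{universally $R$-trivial} if $X(L)$ consists of one $R$-equivalence class for every field extension $L/k$. Smooth proper retract rational varieties have this property, see Section \ref{sec:prelim}.

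\begin{theorem}\label{thm:main}
Let $k$ be an algebraically closed field of characteristic $0$ or $2$. Let $n\geq1$, $r\geq 2$ and $2\leq d_1\leq\dots\leq d_r$ be integers such that
\begin{equation}\label{eq:degrees}
(d_1,\dots,d_r)\neq(2,\dots,2)\quad\text{and}\quad(d_1,\dots,d_r)\neq(2,3).
\end{equation}
Then a very general complete intersection $X\subset\proj^{n+r}_k$ of multidegree $(d_1,\dots,d_r)$ is not universally $R$-trivial. In particular, it is neither stably nor retract rational. Moreover, there are smooth complete intersections of this multidegree and dimension over $\Q$ which are not universally $R$-trivial over $\C$.
\end{theorem}

The examples over $\Q$ are given by congruences. For instance, let $X\subset\proj^{n+3}_\Q$ be any smooth $(2,2,3)$ complete intersection with integral equations which modulo $2$, in a standard affine chart, read
\begin{equation}\label{eq:explicit}
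z=y^2,\qquad w^2+w=yz,\qquad y=x_1^2+x_1x_2^2+x_2x_3^2+\dots+x_{n-1}x_n^2.
\end{equation}
Then $X_\C$ is not retract rational.

By \cite{Hot26,BBPZ26,LX26}, a very general hypersurface of degree at least $4$ and positive dimension has no decomposition of the diagonal, in any characteristic. Together with Theorem \ref{thm:main}, this leaves three families.

\begin{cor}\label{cor:main}
Let $X$ be a very general complete intersection of positive dimension, cut out by equations of degree at least $2$, over an algebraically closed field of characteristic $0$ or $2$. If $X$ is retract rational, then its multidegree is $(2,\dots,2)$, $(3)$ or $(2,3)$.
\end{cor}

The first exception is necessary, since an intersection of $r$ quadrics is rational once its dimension is large compared to $r$. We do not settle the other two over algebraically closed fields. For cubic hypersurfaces, however, one parameter in the ground field suffices.

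\begin{theorem}\label{thm:cubics}
Let $k$ be algebraically closed and let $n\geq3$. The following smooth cubic hypersurfaces in $\proj^n$ have a rational point, but no decomposition of the diagonal. In particular, they are not retract rational over their ground fields.
\begin{enumerate}[label=(\roman*)]
\item The cubic $\{G_0=sG_1\}$ over $k(s)$, where $k$ has characteristic $0$ or $2$ and $(G_0,G_1)$ is a very general pair of cubic forms over $k$.
\item The cubic $\{\sum_{j=1}^nx_{j-1}x_j^2+sx_0^3+s^2x_0^2x_n=0\}$ over $k((s))$, where $k$ has characteristic $2$.
\end{enumerate}
\end{theorem}

Pointed cubics without a decomposition of the diagonal over non-closed fields are constructed in \cite{CL17,CT16}. In the earlier examples over extensions of $\C$ that we know of, the number of parameters in the ground field grows with the dimension.

\begin{remark}
The statement on very general complete intersections holds inside any smooth projective variety, see Theorem \ref{thm:general}. We also obtain retract irrational cubic hypersurface bundles over $\proj^2$ of every relative dimension, see Corollary \ref{cor:bundles}.
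\end{remark}

We outline the argument. We call a rational point of an affine variety \emph{confined} if no chain of rational curves joins it to a rational point at infinity. A point is confined as soon as one of its specializations is. Let
\[
f=x_1^2+x_1x_2^2+\dots+x_{n-1}x_n^2 .
\]
In characteristic $2$, there is a point $p$ over a Laurent field at which the gradient of $f$ is negligible compared to its quadratic part, and this quadratic part is anisotropic. The level set of $f$ through $p$ then specializes to a cone whose only rational point is the vertex. So $p$ is confined in its level set. This leads to Theorem \ref{thm:cubics}.

For Theorem \ref{thm:main} we must also prevent rational curves from changing the value of $f$. The first two equations in \eqref{eq:explicit} do this: they make the value of $f$ a coordinate on an elliptic curve.

Several of the tools come from earlier work. Specialization of $R$-equivalence is due to Koll\'ar and Madore, see \cite{Kol04}. It is applied to retract rationality by Hotchkiss--Stapleton \cite{HS25} and, with a degeneration to characteristic $2$, by Fiammengo--L\"uders \cite{FL26}. Degenerations to positive characteristic go back to Koll\'ar \cite{Kol95} and Totaro \cite{Tot16}. We take the use of affine models from Lange--Schreieder \cite{LS24} and Lange--Zhang \cite{LZ25}; confined points are an analogue for $R$-equivalence of their relative obstruction. The new steps are Proposition \ref{prop:key} and its combination with an elliptic base.

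Section \ref{sec:prelim} contains preliminaries. In Section \ref{sec:confined} we define confined points, and in Section \ref{sec:cubic} we construct one. The main results are proved in Section \ref{sec:proofs}. Appendix \ref{appendix} illustrates the key proposition for $n=2$ and $n=3$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notations}
Schemes over a field or a discrete valuation ring (dvr) are separated and of finite type. Varieties are geometrically integral. Subscripts denote base change.

A tuple of forms over $k$ is \emph{very general} if its coefficients are algebraically independent over the prime field. For forms on a given projective variety $Y$, we require independence over a finitely generated field of definition of $Y$. Over an uncountable field, this excludes countably many proper closed subsets of the parameter space. By Bertini's theorem, a very general complete intersection of positive dimension in a smooth projective variety is a smooth variety.

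A variety $X$ is \emph{retract rational} if there are dense open subsets $U\subset X$ and $V\subset\aff^m$ and morphisms $U\to V\to U$ whose composition is the identity. Stably rational varieties over infinite fields are retract rational. A smooth proper $k$-variety $X$ has a decomposition of the diagonal if and only if $\deg\colon\CH_0(X_L)\to\Z$ is an isomorphism for all field extensions $L/k$, see \cite[Lemma 1.3]{ACTP17}.

\subsection{$R$-equivalence}
Let $X$ be a proper scheme over a field $F$. Then \emph{$R$-equivalence} is the equivalence relation on $X(F)$ generated by $\varphi(a)\sim\varphi(b)$ for all $F$-morphisms $\varphi\colon\proj^1_F\to X$ and all $a,b\in\proj^1(F)$. We call its classes \emph{$R$-classes}. The next two lemmas are well known, see \cite{Kol04} and \cite[Section 2.2]{FL26}. We include their short proofs.

\begin{lemma}\label{lem:specialization}
Let $B$ be a dvr with fraction field $F$ and residue field $\kappa$, and let $\mathcal X$ be a proper $B$-scheme. Then the map $\mathcal X(F)=\mathcal X(B)\to\mathcal X(\kappa)$ sends $R$-equivalent points to $R$-equivalent points.
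\end{lemma}

\begin{proof}
Let $\varphi\colon\proj^1_F\to\mathcal X_F$ be a morphism. By elimination of indeterminacy on regular surfaces \cite[Tag 0C5H]{Stacks}, it extends to a morphism $S\to\mathcal X$, where $S$ is obtained from $\proj^1_B$ by successively blowing up closed points of the special fibre. Points of $\proj^1(F)$ extend to sections of $S$. It therefore suffices to show that $S_\kappa(\kappa)$ is a single $R$-class.

This holds for $\proj^1_B$. Suppose that it holds for $S$, and let $S'\to S$ be the blow-up of a closed point of $S_\kappa$. Each fibre of $S'_\kappa(\kappa)\to S_\kappa(\kappa)$ is a point or the set of rational points of an exceptional curve $\proj^1_\kappa$, so it lies in one $R$-class. Every non-constant morphism $\proj^1_\kappa\to S_\kappa$ lifts to $S'_\kappa$. Hence $S'_\kappa(\kappa)$ is a single $R$-class.
\end{proof}

\begin{lemma}\label{lem:retract}
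A smooth proper retract rational variety $X$ over an infinite field $k$ is universally $R$-trivial and has a decomposition of the diagonal.
\end{lemma}

\begin{proof}
Let $U\to V\to U$ be as above. As $V(k)\neq\emptyset$, there is a point $o\in U(k)$. Over any extension of $k$, two rational points of $U$ are $R$-equivalent in $X$: join their images in $V$ by a line and map this line to $X$.

Let $x\in X(L)$ for some extension $L/k$. Since $X$ is smooth and $U$ is dense, $x$ is the specialization of a point of $U(L((t)))$. By Lemma \ref{lem:specialization}, $x$ is $R$-equivalent to $o$. This proves the first claim. Applying it to the residue fields of closed points of $X_L$ and pushing forward, we see that $[o]$ generates $\CH_0(X_L)$.
\end{proof}

\subsection{The general setup}

\begin{setup}\label{setup}
Let $k_0$ be an algebraically closed field of characteristic $2$. Let $\OO$ be a complete dvr with residue field $k_0$, uniformizer $\pi$ and fraction field $K$. Fix an algebraic closure $\overline K$.

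Given a field extension $F/k_0$, we choose a complete dvr $A\supset\OO$ with uniformizer $\pi$ and residue field $F$. It exists by \cite[Theorem 29.1]{Mat86}. Every finite extension $K'/K$ is totally ramified, so its valuation ring $\OO'$ is obtained from $\OO$ by adjoining a root of an Eisenstein polynomial. This polynomial remains Eisenstein over $A$. Hence
\[
A_{K'}:=A\otimes_\OO\OO'
\]
is a dvr with the same residue field $F$, see \cite[I, \S6 and II, \S2]{Ser79}. It follows that
\begin{equation}\label{eq:L}
L:=\Frac(A)\otimes_K\overline K=\bigcup_{K'}\Frac(A_{K'})
\end{equation}
is a field containing $\overline K$.
\end{setup}

\section{Confined points}\label{sec:confined}

We need a way to say that an $R$-class stays inside an open subscheme, without reference to a compactification.

\begin{definition}\label{def:confined}
Let $U$ be a scheme over a field $F$. A subset $T\subset U(F)$ is a \emph{trap} if the following holds. Whenever $C\subset\proj^1_F$ is open and $\varphi\colon C\to U$ is a morphism such that $\varphi(C(F))$ meets $T$, the morphism $\varphi$ extends to an open subset containing $\proj^1(F)$ and maps $\proj^1(F)$ into $T$. A point of $U(F)$ is \emph{confined in $U$} if it lies in a trap.
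\end{definition}

\begin{lemma}\label{lem:compactification}
Let $U$ be an open subscheme of a proper $F$-scheme $X$. A point $p\in U(F)$ is confined in $U$ if and only if its $R$-class in $X(F)$ is contained in $U(F)$.
\end{lemma}

\begin{proof}
Let $T$ be a trap and let $\psi\colon\proj^1_F\to X$ be a morphism such that $\psi(\proj^1(F))$ meets $T$. Apply the definition to $\psi^{-1}(U)\to U$. The extension agrees with $\psi$, as $X$ is separated. Thus $\psi(\proj^1(F))\subset T$, and $T$ is a union of $R$-classes of $X(F)$.

Conversely, every morphism from a non-empty open subset of $\proj^1_F$ to $U$ extends to a morphism $\proj^1_F\to X$. So an $R$-class of $X(F)$ which is contained in $U(F)$ is a trap.
\end{proof}

\begin{lemma}\label{lem:lift}
Let $B$ be a dvr with fraction field $F$ and residue field $\kappa$. Let $\mathcal U$ be an affine $B$-scheme and let $P\in\mathcal U(B)$. If $P_\kappa$ is confined in $\mathcal U_\kappa$, then $P_F$ is confined in $\mathcal U_F$.
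\end{lemma}

\begin{proof}
Embed $\mathcal U$ as an open subscheme of a projective $B$-scheme $\mathcal X$. Let $Q\in\mathcal X(B)$ be such that $Q_F$ is $R$-equivalent to $P_F$. By Lemma \ref{lem:specialization}, $Q_\kappa$ is $R$-equivalent to $P_\kappa$. By Lemma \ref{lem:compactification}, it lies in $\mathcal U_\kappa$. Since $\mathcal U$ is open, $Q$ factors through $\mathcal U$. We conclude by Lemma \ref{lem:compactification}.
\end{proof}

\begin{lemma}\label{lem:fibre}
Let $E$ be an elliptic curve over $F$, let $\rho\colon U\to E$ be a morphism and let $p\in U(F)$. If $p$ is confined in the fibre $V=\rho^{-1}(\rho(p))$, then it is confined in $U$.
\end{lemma}

\begin{proof}
Let $T\subset V(F)$ be a trap of $V$ containing $p$, and let $\varphi\colon C\to U$ be as in Definition \ref{def:confined}. The composition $\rho\circ\varphi$ is constant, with value $\rho(p)$. As $C$ is reduced, $\varphi$ factors through $V$. Hence $T$ is also a trap of $U$.
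\end{proof}

\section{A particular cubic in characteristic two}\label{sec:cubic}

Fix $n\geq1$ and consider the polynomial
\begin{equation}\label{eq:f}
f=\sum_{j=1}^nx_{j-1}x_j^2\in\Z[x_1,\dots,x_n],\qquad\text{where }x_0:=1.
\end{equation}
In this section, $k_0$ is an algebraically closed field of characteristic $2$.

\subsection{A confined point on a level set}

\begin{construction}\label{const:point}
Let $\kappa=k_0(a_1,\dots,a_n)$ be a rational function field, put $a_0=1$, and let $F=\kappa((t))$. Define
\[
e=3\cdot4^n,\qquad m_j=4^n-4^{n-j},\qquad l_j=3\cdot4^{n-j}\qquad(0\leq j\leq n).
\]
Then $m_0=0$, and for $1\leq j\leq n$ we have
\begin{equation}\label{eq:weights}
m_{j-1}+2m_j+2l_j=e,\qquad l_{j-1}=4l_j.
\end{equation}
We set
\[
p=(t^{m_1}a_1,\dots,t^{m_n}a_n)\in\aff^n(F),\qquad c=f(p)=\sum_{j=1}^nt^{e-2l_j}a_{j-1}a_j^2.
\]
The $t$-adic valuation of $c$ is $e-2l_1=e/2>0$. In particular, $c\notin k_0$.
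\end{construction}

We allow a small perturbation of $f$ in the next statement. It is needed only for Theorem \ref{thm:cubics} (ii).

\begin{proposition}[Key proposition]\label{prop:key}
With the notation of Construction \ref{const:point}, let $\tilde f=f+t^eg$ for some $g\in\kappa[[t]][x_1,\dots,x_n]$, and let
\[
V=\{\tilde f=\tilde f(p)\}\subset\aff^n_F.
\]
Then the following hold.
\begin{enumerate}[label=(\alph*)]
\item The point $p$ is confined in $V$.
\item The class of $p$ in $\CH_0(V)$ is non-zero.
\end{enumerate}
\end{proposition}

\begin{proof}
We introduce coordinates $u_1,\dots,u_n$ on $\aff^n_F$, centred at $p$, by
\[
x_j=t^{m_j}(a_j+t^{l_j}u_j).
\]
This formula also holds for $j=0$ if we put $u_0=0$. Since the characteristic is $2$, we have $x_j^2=t^{2m_j}(a_j^2+t^{2l_j}u_j^2)$. Using \eqref{eq:weights}, we find
\begin{align*}
x_{j-1}x_j^2&=t^{e-2l_j}\,(a_{j-1}+t^{4l_j}u_{j-1})(a_j^2+t^{2l_j}u_j^2)\\
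&=t^{e-2l_j}a_{j-1}a_j^2+t^e\bigl(a_{j-1}u_j^2+t^{2l_j}a_j^2u_{j-1}+t^{4l_j}u_{j-1}u_j^2\bigr).
\end{align*}
Moreover, $g(x)-g(p)$ is divisible by $t$ in $\kappa[[t]][u]$. Summing over $j$ gives
\[
\tilde f(x)-\tilde f(p)=t^eH(u),
\]
where $H\in\kappa[[t]][u]$ satisfies $H(0)=0$ and
\[
H\equiv q:=u_1^2+a_1u_2^2+\dots+a_{n-1}u_n^2\pmod t.
\]
Thus $\mathcal V=\{H=0\}\subset\aff^n_{\kappa[[t]]}$ is a flat model of $V$. Its special fibre is the cone $Z=\{q=0\}\subset\aff^n_\kappa$, and $p$ specializes to the vertex.

The form $q$ is anisotropic over every finite separable extension $\kappa'/\kappa$. Indeed, the derivations $\partial/\partial a_i$ extend to $\kappa'$ and kill squares. If $q(u)=0$ with $u\in(\kappa')^n$, then applying $\partial/\partial a_{j-1}$ gives $u_j=0$ for $j\geq2$. It follows that $u_1=0$ as well.

Let $\overline Z=\{q=0\}\subset\proj^n_\kappa$ be the projective cone. Its only $\kappa$-point is the vertex, which is therefore confined in $Z$ by Lemma \ref{lem:compactification}. Lemma \ref{lem:lift} proves (a).

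Extensions of $\kappa$ of odd degree are separable. So every closed point of $\overline Z\setminus Z$ has even degree. By the localization sequence, the degree on $\overline Z$ induces a homomorphism $\CH_0(Z)\to\Z/2$. Its composition with the specialization map $\CH_0(V)\to\CH_0(Z)$ of \cite[\S20.3]{Ful98} sends $[p]$ to $1$. This proves (b).
\end{proof}

\subsection{A fibration over an elliptic curve}

Let $E$ be the elliptic curve over $k_0$ with affine equation $w^2+w=y^3$, and define
\begin{equation}\label{eq:U}
U_n=\{w^2+w=y^3,\ \ y=f(x_1,\dots,x_n)\}\subset\aff^{n+2}_{k_0}.
\end{equation}
This is an \'etale double cover of $\aff^n$, so it is smooth of dimension $n$. Adjoining the coordinate $z=y^2$ identifies it with the scheme \eqref{eq:explicit}.

\begin{cor}\label{cor:U}
Let $F$ be as in Construction \ref{const:point}. Then $(U_n)_F$ has a confined $F$-point.
\end{cor}

\begin{proof}
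As $c\in t\kappa[[t]]$, Hensel's lemma gives $w_0\in F$ with $w_0^2+w_0=c^3$. The coordinates $(y,w)$ define a morphism $(U_n)_F\to E_F$. Its fibre over $(c,w_0)$ is $\{f=c\}\subset\aff^n_F$. By Proposition \ref{prop:key} (a) and Lemma \ref{lem:fibre}, the point $(c,w_0,p)$ is confined.
\end{proof}

\section{Proof of the main results}\label{sec:proofs}

\subsection{A specialization criterion}

We work in Setup \ref{setup}.

\begin{proposition}\label{prop:criterion}
Let $X$ be a proper $K$-scheme and let $n\geq1$. Suppose that there is an affine $\OO$-scheme $\mathcal U$ such that
\begin{enumerate}[label=(\roman*)]
\item $\mathcal U_K$ is isomorphic to an open subscheme of $X$;
\item the special fibre of $\mathcal U$ is isomorphic to $U_n$, and $\mathcal U$ is smooth over $\OO$ along it.
\end{enumerate}
Then there is a field extension $L/\overline K$ such that $X(L)$ has at least two $R$-classes.
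\end{proposition}

\begin{proof}
Let $F$ be as in Corollary \ref{cor:U}, and let $A$ and $L$ be attached to $F$ as in Setup \ref{setup}. By (ii) and Hensel's lemma, the confined point of $U_n(F)$ lifts to a point $P\in\mathcal U(A)$. For every finite extension $K'/K$, the dvr $A_{K'}$ has residue field $F$. So Lemma \ref{lem:lift} shows that $P$ is confined in $\mathcal U_{\Frac(A_{K'})}$.

The scheme $\mathcal U_K$ is affine of positive dimension, hence not proper. Thus there is a point $Q\in X(\overline K)$ outside $\mathcal U_K$. Suppose that $P$ and $Q$ are $R$-equivalent in $X(L)$. By \eqref{eq:L}, a chain of rational curves joining them is defined over $\Frac(A_{K'})$ for some $K'$. This contradicts Lemma \ref{lem:compactification}.
\end{proof}

\subsection{Complete intersections}

We first write down equations for each multidegree.

\begin{construction}\label{const:equations}
Consider the following polynomials over $\OO$:
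\[
g_0=w^2+w+y^3,\qquad g_1=z+y^2,\qquad g_2=w^2+w+yz,\qquad g_3=y+f.
\]
Modulo $\pi$, both $(g_0,g_3)$ and $(g_1,g_2,g_3)$ define $U_n$. Their Jacobian determinants with respect to $(y,w)$ and $(y,z,w)$, respectively, are equal to $1$ modulo $\pi$.

For $g\in\OO[y,z,w]$, let $g^\sharp$ be the result of substituting $x_1=g/\pi$ in $\pi^2g_3$. Explicitly,
\[
g^\sharp=g^2+\pi gx_2^2+\pi^2\bigl(y+x_2x_3^2+\dots+x_{n-1}x_n^2\bigr),
\]
where terms involving some $x_j$ with $j>n$ are omitted. Rescaled coordinates of a similar kind are used for quartics in \cite{LX26}.

Let $r\geq2$ and let $2\leq d_1\leq\dots\leq d_r$ satisfy \eqref{eq:degrees}. We define polynomials $h_1,\dots,h_r$ in $n+r$ variables, with $\deg h_i\leq d_i$, as follows.
\begin{enumerate}[label=(\alph*)]
\item If $r\geq3$, take $(v_1,\dots,v_{r-3},g_1,g_2,g_3)$ in the variables $v_1,\dots,v_{r-3}$, $y,z,w$, $x_1,\dots,x_n$.
\item If $r=2$ and $d_1\geq3$, take $(g_0,g_3)$ in the variables $y,w,x_1,\dots,x_n$.
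\item If $r=2$, $d_1=2$ and $d_2\geq4$, take $(g_1,g_2^\sharp)$ in the variables $y,z,w,x_2,\dots,x_n$.
\end{enumerate}
By \eqref{eq:degrees}, these are all the cases.
\end{construction}

\begin{proposition}\label{prop:open}
Let $(d_1,\dots,d_r)$ be as in Construction \ref{const:equations}. Let $Y\subset\proj^M_K$ be a smooth projective variety of dimension $n+r$ with a $K$-point. Then there is a non-empty, $\pi$-adically open set of tuples $(G_1,\dots,G_r)$ of forms of degrees $d_1,\dots,d_r$ over $K$ for which
\[
X=Y\cap\{G_1=\dots=G_r=0\}
\]
satisfies the hypotheses of Proposition \ref{prop:criterion}.

If $Y=\proj^{n+r}_K$, it suffices that the $G_i$ have coefficients in $\OO$ and that, in a standard affine chart, $G_i\equiv h_i$ modulo $\pi$ in cases \textup{(a)} and \textup{(b)}, and modulo $\pi^3$ in case \textup{(c)}.
\end{proposition}

\begin{proof}
Choose an affine chart of $\proj^M_K$ with coordinates $\xi_1,\dots,\xi_{n+r},\eta_1,\dots,\eta_m$ such that the origin lies on $Y$ and the tangent space there is $\{\eta=0\}$. By smoothness, there are polynomials
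\[
D_j=\eta_j+(\text{terms of order}\geq2)\quad(1\leq j\leq m),\qquad b=1+(\text{terms of order}\geq1)
\]
such that $Y$ is defined by $D_1,\dots,D_m$ on the open set $\{b\neq0\}$. Divide all coordinates and all $D_j$ by the same high power of $\pi$. We may then assume that $D_j$ and $b$ have coefficients in $\OO$, with $D_j\equiv\eta_j$ and $b\equiv1$ modulo $\pi$. The affine scheme
\[
\mathcal Y=\Spec\OO[\xi,\eta,b^{-1}]/(D_1,\dots,D_m)
\]
is smooth along its special fibre, which is $\aff^{n+r}_{k_0}$ with coordinates $\xi$. Its generic fibre is open in $Y$. For $Y=\proj^{n+r}_K$ we simply take $\mathcal Y=\aff^{n+r}_\OO$.

Identify the $\xi_i$ with the variables of Construction \ref{const:equations}, and forms of degree $d$ with polynomials of degree at most $d$ in $\xi,\eta$. Let $G_i\in\OO[\xi,\eta]$ have degree at most $d_i$ and satisfy the stated congruences. These tuples form a non-empty open set.

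In cases (a) and (b), let $\mathcal U=\{G_1=\dots=G_r=0\}\subset\mathcal Y$. In case (c), adjoin a coordinate $x_1$ and let $\mathcal U\subset\mathcal Y\times\aff^1$ be defined by
\begin{equation}\label{eq:modelc}
G_1=0,\qquad g_2=\pi x_1,\qquad g_3+\pi^{-2}(G_2-g_2^\sharp)=0.
\end{equation}
Over $K$, the second equation eliminates $x_1$ and turns the third into $\pi^{-2}G_2=0$. Modulo $\pi$, the three equations become $g_1=g_2=g_3=0$.

In each case, $\mathcal U_K$ is open in $X$ and the special fibre is $U_n$. Smoothness along the special fibre follows from the Jacobian criterion.
\end{proof}

\begin{theorem}\label{thm:general}
Let $k$, $n$ and $(d_1,\dots,d_r)$ be as in Theorem \ref{thm:main}. Let $Y\subset\proj^M_k$ be a smooth projective variety of dimension $n+r$. Then the intersection $X$ of $Y$ with very general hypersurfaces of degrees $d_1,\dots,d_r$ is not universally $R$-trivial. In particular, it is not retract rational.
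\end{theorem}

\begin{proof}
Let $k_1\subset k$ be a finitely generated field of definition of $Y$ over which the coefficients of the hypersurfaces are algebraically independent. After a finite extension of $k_1$, we may assume that $Y$ has a $k_1$-point.

Choose an algebraically closed field $k_0$ of characteristic $2$ whose cardinality exceeds that of $k$. Let $\OO$ be the ring of Witt vectors $W(k_0)$ if $k$ has characteristic $0$, and $k_0[[\pi]]$ otherwise. The transcendence degree of $K$ over its prime field exceeds the cardinality of $k$. After replacing $K$ by a finite extension, we can therefore embed $k_1$ into $K$.

Every ball in $K$ is uncountable. Choosing coefficients one at a time, we find a tuple $(G_1,\dots,G_r)$ in the open set of Proposition \ref{prop:open} whose coefficients are algebraically independent over $k_1$. There is a $k_1$-embedding $k\hookrightarrow\overline K$ which sends the equations of $X$ to $G_1,\dots,G_r$. By Proposition \ref{prop:criterion}, $X(L)$ has at least two $R$-classes for some extension $L/k$. The last assertion follows from Lemma \ref{lem:retract}.
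\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The statement on very general complete intersections is the case $Y=\proj^{n+r}$ of Theorem \ref{thm:general}.

For the examples over $\Q$, take $\OO=W(k_0)$ and $\pi=2$, with $k_0$ so large that $\C$ embeds into $\overline K$. The polynomials $h_i$ then have integer coefficients. The tuples of integral forms which satisfy the congruences of Proposition \ref{prop:open} are Zariski dense in the space of all tuples. So some of them define smooth complete intersections $X$ over $\Q$. For every such $X$, Proposition \ref{prop:criterion} shows that $X_\C$ is not universally $R$-trivial. This includes the examples \eqref{eq:explicit}.
\end{proof}

A quadric bundle over $\proj^2_\C$ of relative dimension at least $3$, with smooth generic fibre, is rational by the Tsen--Lang theorem. There is no such bound for cubics.

\begin{cor}\label{cor:bundles}
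Let $k$ be algebraically closed of characteristic $0$ or $2$. For all $d\geq6$ and $m\geq1$, a very general hypersurface of bidegree $(d,3)$ in $\proj^2_k\times\proj^m_k$ is not universally $R$-trivial, and hence not retract rational.
\end{cor}

\begin{proof}
Put $n=m+1$. Use affine coordinates $(y,w)$ on $\proj^2$ and $(x_2,\dots,x_n)$ on $\proj^m$. The polynomial $g_0^\sharp$ has degree at most $6$ in the first group of variables and at most $3$ in the second. Let $G$ be a polynomial over $\OO$ of bidegree at most $(d,3)$ with $G\equiv g_0^\sharp$ modulo $\pi^3$. As in \eqref{eq:modelc}, the equations
\[
g_0=\pi x_1,\qquad g_3+\pi^{-2}(G-g_0^\sharp)=0
\]
define a model of the affine hypersurface $\{G=0\}$ which is smooth along its special fibre $U_n$. Now choose $G$ with algebraically independent coefficients and conclude as in the proof of Theorem \ref{thm:general}.
\end{proof}

\begin{remark}\label{rem:limits}
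The argument has three limitations. First, it spends one cubic equation on $f$ and needs the remaining equations to produce a curve of positive genus. This is why the multidegrees $(3)$ and $(2,3)$ are not reached. Second, the expansion in Proposition \ref{prop:key} needs characteristic $2$, so we obtain nothing in odd characteristic. Third, Lemma \ref{lem:fibre} uses that $R$-equivalence involves only rational curves. We therefore do not know whether a very general $(2,2,3)$ complete intersection of large dimension has a decomposition of the diagonal.
\end{remark}

\subsection{Cubic hypersurfaces over function fields and Laurent fields}

Here the value of $f$ is a parameter of the ground field. No elliptic curve is needed, and we can use zero-cycles.

\begin{proof}[Proof of Theorem \ref{thm:cubics}]
(i) Let $X$ be the given cubic. It is smooth because $\{G_0=0\}$ is smooth. As $n\geq3$, there is a $k$-point $Q$ with $x_0=G_0=G_1=0$, and it is a rational point of $X$.

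As in the proof of Theorem \ref{thm:general}, we can embed $k$ into the field $\overline K$ of a suitable Setup \ref{setup} such that $G_0$ and $G_1$ have coefficients in $\OO$ and, in the chart $x_0=1$,
\[
G_0\equiv f,\qquad G_1\equiv1\pmod\pi.
\]
Let $F$, $p$ and $c$ be as in Construction \ref{const:point}, and let $A$ and $L$ be attached to $F$. Choose a lift $\sigma\in A$ of $c$. Then $\sigma\notin\overline K$, since an element of $A_{K'}\cap K'$ has residue in $k_0$ and $c\notin k_0$. So $\sigma$ is transcendental over $\overline K$, and $s\mapsto\sigma$ defines an embedding $k(s)\hookrightarrow L$.

The scheme $\mathcal W=\{G_0=\sigma G_1\}\subset\aff^n_A$ is flat over $A$ with special fibre $V=\{f=c\}$. The derivative $\partial f/\partial x_1=x_2^2$ does not vanish at $p$. Hence $p$ lifts to a point $P\in\mathcal W(A)$. For every finite extension $K'/K$, the specialization map
\[
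\CH_0(\mathcal W_{\Frac(A_{K'})})\longrightarrow\CH_0(V)
\]
sends $[P]$ to $[p]$, which is non-zero by Proposition \ref{prop:key} (b). By \eqref{eq:L}, we get $[P]\neq0$ in $\CH_0(\mathcal W_L)$.

The scheme $\mathcal W_L$ is the open subset $\{x_0\neq0\}$ of $X_L$. Thus $[P]-[Q]\in\CH_0(X_L)$ has degree zero and restricts to a non-zero class. So $X$ has no decomposition of the diagonal.

(ii) The partial derivatives of the equation are $x_1^2+sx_0^2$, $x_2^2,\dots,x_n^2$ and $s^2x_0^2$. They have no common zero, so the cubic $X$ is smooth. It contains $Q=(0:\dots:0:1)$.

Apply Construction \ref{const:point} with $k_0=k$, and let $p_n$ be the last coordinate of $p$. By Hensel's lemma, there is $\sigma\in t\kappa[[t]]$ with $\sigma+\sigma^2p_n=c$. Its valuation is that of $c$, namely $e/2$. The substitution $s\mapsto\sigma$ embeds $k((s))$ into $F$.

Put $\tilde f=f+\sigma^2x_n$. Then $\tilde f\equiv f$ modulo $t^e$ and $\tilde f(p)=\sigma$. So the chart $x_0=1$ of $X_F$ is $\{\tilde f=\tilde f(p)\}$. By Proposition \ref{prop:key} (b), the class $[p]-[Q]\in\CH_0(X_F)$ is non-zero.

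In both cases, $X$ is not retract rational by Lemma \ref{lem:retract}.
\end{proof}

\appendix

\section{Two small cases}\label{appendix}

\begin{example}
Let $n=2$. The level set $V$ is the curve $x_1^2+x_1x_2^2=c$. The element $c$ is not a square in $F$, as $\partial c/\partial a_1\neq0$. The projective closure of $V$ is smooth except at the closed point $\{x_1^2=c,\ x_2=0\}$. It is regular there, since $x_2$ generates the maximal ideal. So it is a regular curve of arithmetic genus one, and by L\"uroth's theorem it receives no non-constant map from $\proj^1_F$. Every $F$-point of $V$ is confined.

Over $\overline F$ the curve becomes a cuspidal cubic, like the generic fibre of a quasi-elliptic surface. Proposition \ref{prop:key} can be seen as an analogue of this example in higher dimension.
\end{example}

\begin{example}
Let $n=3$. Then $e=192$, $(m_1,m_2,m_3)=(48,60,63)$ and $(l_1,l_2,l_3)=(48,12,3)$. The level set is the cubic surface
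\[
x_1^2+x_1x_2^2+x_2x_3^2=t^{96}a_1^2+t^{168}a_1a_2^2+t^{186}a_2a_3^2.
\]
Substitute
\[
x_1=t^{48}a_1+t^{96}u_1,\qquad x_2=t^{60}a_2+t^{72}u_2,\qquad x_3=t^{63}a_3+t^{66}u_3.
\]
After division by $t^{192}$, the equation becomes
\[
u_1^2+a_1u_2^2+a_2u_3^2+t^6a_3^2u_2+t^{12}u_2u_3^2+t^{24}a_2^2u_1+t^{48}u_1u_2^2=0.
\]
Modulo $t$, this is the cone over the conic $u_1^2+a_1u_2^2+a_2u_3^2=0$, which has no $\kappa$-point. By Lemma \ref{lem:specialization}, every $F$-point of the projective surface which is $R$-equivalent to $p$ has $u_1,u_2,u_3\in t\kappa[[t]]$.
\end{example}

\end{document}
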